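\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Golden gates in every dimension}
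\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubotzky, Phillips and Sarnak found finite subsets of $PU(2)$ whose words cover almost all of the group at the optimal rate, up to a polylogarithmic factor. Such sets, equipped with efficient compiling algorithms, are called golden gates. They have been constructed in $PU(n)$ for $n=2,3,4,8$, from definite unitary groups of class number one, and there are no such groups for $n>8$. In this paper we prove that golden gates exist in $PU(n)$ for every $n$.

Our gates lie in a $2$-arithmetic lattice whose class number plays no role. Transitivity on the Bruhat--Tits building is replaced by oriented percolation in its two-dimensional flats, and the Ramanujan conjecture, which fails here, by a density estimate. For $n\ge4$ we also give a randomized polynomial-time algorithm, free of heuristics, which approximates any element of $PU(n)$ within distance $\delta$ by a word of length $O(\log 1/\delta)$.
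\end{abstract}

\keywords{Golden gates, Bruhat--Tits buildings, oriented percolation, automorphic representations of unitary groups, Sarnak--Xue density}
\subjclass[2020]{Primary 11F70; Secondary 22E40, 60K35, 81P68}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\mu$ be the Haar probability measure on $U=PU(n)$, and fix a bi-invariant Riemannian metric on $U$. For a finite set $W\subset U$, let $B(W,\e)$ be the union of the balls of \emph{volume} $\e$ around its points. If $B(W,\e)$ contains most of $U$, then
\begin{equation}\label{eq:volume}
\e\gg 1/|W|.
\end{equation}
Lubotzky, Phillips and Sarnak \cite{LPS} constructed generators of a dense subgroup of $PU(2)$ whose words of a given length attain \eqref{eq:volume} up to a polylogarithmic factor. Sarnak \cite{Sar} and Parzanchevski and Sarnak \cite{PS} combined this with algorithms for finding the words, and named such generators \emph{golden gates}. In quantum computation, they are optimal instruction sets for one qubit.

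Evra and Parzanchevski \cite{EP} extended the notion to $PU(n)$, which raises the problem of deciding for which $n$ golden gates exist. They solved it for $n=3$, and Dalal, Evra and Parzanchevski \cite{DEP} treat $n=4,8$. All these constructions start from a definite unitary group of class number one. By Mohammadi and Salehi Golsefidy \cite{MSG}, no such group exists when $n>8$. We show that golden gates exist nonetheless, for every $n$.

\subsection{Golden gates}

For a finite set $S\subset U$, let $S^\ell$ be the set of products of $\ell$ elements of $S$. Let $S^{(\ell)}=S^\ell\setminus\bigcup_{k<\ell}S^k$, and let $\langle S\rangle=\bigcup_\ell S^\ell$ be the semigroup generated by $S$.

\begin{defn}\label{def:golden}
The set $S$ is a \emph{golden gate set} if it has the following properties.
\begin{enumerate}
\item \emph{Covering}: for some polynomial $p$, we have $\mu(B(S^{(\ell)},\e_\ell))\to1$, where $\e_\ell=p(\log|S^{(\ell)}|)/|S^{(\ell)}|$.
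\item \emph{Growth}: $|S^{(\ell)}|$ grows exponentially.
\item \emph{Navigation}: an element of $\langle S\rangle$, given as a matrix, can be written as a shortest word in $S$ in polynomial time.
\item \emph{Approximation}: there are a constant $N$ and a randomized polynomial-time algorithm which, given $g,\e,\ell$ with $B(g,\e)\cap S^{(\ell)}\neq\emptyset$, finds a word of length at most $N\ell$ in $B(g,\e)$.
\end{enumerate}
\end{defn}

Conditions (1)--(3) are those of \cite[\S2.2]{EP}. Condition (4) asks for a word within a constant factor of the shortest, as in \cite{PS}. In \cite{EP} it is phrased differently: $g$ should be a product of boundedly many elements, for each of which a shortest word can be found. We also factor $g$, but we do not claim that the words found for the factors are shortest.

The set $S_{n,R}$ in our main theorem is defined in \eqref{eq:gates}. It consists of the unitary matrices over the $2$-integers of $\Q(\sqrt{-7},\sqrt{-3})$ which lie in one of $R+1$ explicit double cosets at the prime $2$.

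\begin{thm}\label{thm:main}
Let $n\geq4$, let $R\equiv2\pmod 4$ be large enough in terms of $n$, and put $Q=4^{(n-1)R}$. Then $S=S_{n,R}$ is a golden gate set in $PU(n)$. Furthermore:
\begin{enumerate}
\item $S^{(\ell)}=S^\ell$, and $Q^\ell\le|S^\ell|\ll\ell\, Q^\ell$ for all $\ell\ge1$.
\item Given any $g\in PU(n)$ and $0<\delta<\frac12$, a word of length $O(\log1/\delta)$ within distance $\delta$ of $g$ can be found in expected time polynomial in $\log1/\delta$.
\end{enumerate}
\end{thm}

The cases $n=2,3$ are those of \cite{PS,EP}, where the algorithm in (4) is heuristic. With them, \emph{golden gates exist in $PU(n)$ for all $n\geq2$}.

For general $n$, it was known that dense generators with algebraic entries have a spectral gap \cite{BG}, so that words of length $O(\log1/\delta)$ are $\delta$-dense \cite{HRC}. This attains \eqref{eq:volume} only up to a power, and does not find the words. Kuperberg's form of the Solovay--Kitaev algorithm \cite{Kup} finds words of length $(\log1/\delta)^{1.44\ldots+o(1)}$. The approximation algorithms of \cite{PS,EP} rest on that of Ross and Selinger \cite{RoSe}, whose analysis assumes a hypothesis on the distribution of primes. Theorem \ref{thm:main}(2) assumes none.

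\subsection{Number theory}

Our gates belong to an arithmetic group $\Gamma\le U$, which is also a cocompact lattice in $PGL_n$ over a $2$-adic field. Automorphic forms control the distribution in $U$ of the elements of $\Gamma$ in a large sphere of the Bruhat--Tits building (see \cite{LPS,Clo02}). There are three obstacles to turning this into a statement about gates.

The first is the class number. If $\Gamma$ is transitive on vertices, a geodesic of length $\ell$ spells a word of length $\ell$. Otherwise, the obvious way to cut a geodesic into generators is to make a detour to the base orbit every $R$ steps. The detours lengthen the word by a constant factor, which costs a power in \eqref{eq:volume}. In higher rank, however, the relevant metric on a flat is of $\ell^1$ type, and two points are joined by many geodesics. We show that, in a random flat, with positive probability one of them meets the base orbit exactly once in every $R$ steps. This is an oriented percolation problem in a dependent environment, and property (T) supplies enough independence to solve it.

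The second is that the Ramanujan conjecture fails for $\Gamma$. Following Sarnak and Xue \cite{SX}, we use instead a bound on the number of non-tempered representations. Marshall \cite{Mar} derived such bounds from endoscopy, and \cite{DEP} applies this idea to golden gates when $n=4,8$. Our geodesics move only in the directions $(i,0,\dots,0,-j)$. For these directions the required bound has a short proof, valid for all $n$.

The third is approximation, which must produce elements of $\langle S\rangle$ and not only of $\Gamma$. We arrange that $\Gamma$ contains the chamber-transitive lattice of $PGL_4(\Q_2)$ with vertex stabilizer $A_7$ (see \cite{KLT}), in which no percolation is needed. We approximate inside this subgroup. As in Kliuchnikov, Maslov and Mosca \cite{KMM}, two spare coordinates absorb the error in a norm equation.

\subsection{Summary of results}

\subsubsection*{\S\ref{sec:lattices} Lattices in Unitary Groups}
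We construct $\Gamma$ and $S$, and show that $S$ has a spectral gap on $U$ (Corollary \ref{cor:gap}).

\subsubsection*{\S\ref{sec:perc} Percolation}
We prove that $S^\ell$ fills a polynomial fraction of the double cosets which contain it (Theorem \ref{thm:growth}).

\subsubsection*{\S\ref{sec:auto} Automorphic Representation Theory}
We prove the density estimate (Proposition \ref{prop:density}), and deduce an essentially optimal second moment bound for these double cosets (Theorem \ref{thm:moment}).

\subsubsection*{\S\ref{sec:alg} Algorithms}
We solve the navigation and approximation problems (Proposition \ref{prop:nav} and Theorem \ref{thm:approx}).

\subsubsection*{\S\ref{sec:golden} Golden Gates}
We deduce Theorem \ref{thm:main}.

\medskip
We have made no attempt to keep $S$ small. It is not closed under inversion, which Definition \ref{def:golden} allows, and its elements have infinite order. Golden gates of finite order are called \emph{super golden}, and our method leaves the following open.

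\begin{question*}
Does $PU(n)$ have super golden gates for every $n$?
\end{question*}

\section{Lattices in Unitary Groups}\label{sec:lattices}

In this section we define the gates and record their basic properties. Throughout, $n\ge4$ and $\N=\{0,1,\dots\}$. Implied constants depend on $n$. In statements about words in $S$ they may also depend on $R$.

\subsection{The fields}

Let $E_0=\Q(\sqrt{-7})$, with ring of integers $\mO_0=\Z[\varpi]$, where $\varpi=\frac{1+\sqrt{-7}}2$ and $\varpi\bar\varpi=2$. Let $E=E_0(\sqrt{-3})$, and let $F=\Q(\sqrt{21})$ be its real subfield, with real places $v,v'$.

The discriminant of $E$ is $21^2$, so $E/F$ is unramified at all finite places. The Minkowski bound of $E$ is less than $4$ and there are no ideals of norm $2$ or $3$, so $E$ has class number one. The prime of $F$ above $7$ splits in $E$, and we write $\sqrt{-7}\,\mO_E=\mathfrak Q\bar{\mathfrak Q}$. The prime $2$ is inert in $F$ and splits in $E/F$. We identify the completion $F_2$ with $E_\varpi$. Its ring of integers $\mO$ has uniformizer $2$ and residue field of order $q=4$.

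\subsection{A transitive lattice in four variables}

By a \emph{flag} we mean a line together with a hyperplane containing it. Let $P_0\le GL_4(\Z_2)$ be the stabilizer of the flag $\langle b_1\rangle\subset\langle b_1,b_2,b_3\rangle$ modulo $2$, where $b_1,\dots,b_4$ is the standard basis. The next proposition is a Hermitian description of the $A_7$ lattice in \cite{KLT}.

\begin{prop}\label{prop:A7}
There is a positive definite Hermitian space $V_0$ of dimension four over $E_0$, with an $\mO_0$-lattice $L_0$ whose dual is $\sqrt{-7}L_0$, such that the following holds. Let $\mathsf A\le\Lambda$ be the isometry groups of $L_0$ and $L_0[1/2]$, and identify the completion of $L_0$ at $\varpi$ with $\Z_2^4$. Then $\mathsf A$ is transitive on the flags of $\F_2^4$, and
\begin{equation}\label{eq:trans}
GL_4(\Q_2)=\Lambda P_0 .
\end{equation}
\end{prop}

\begin{proof}
The perfect group $2.A_7$ has a faithful representation $V_0$ of dimension four over $E_0$, and no nontrivial representation of smaller dimension in any characteristic \cite{Atlas}. So an invariant lattice $L_0$ is irreducible modulo every prime, and is unique up to scaling. After scaling an invariant Hermitian form, the dual of $L_0$ is therefore $L_0$ or $\sqrt{-7}L_0$. In the first case, reduction modulo $\sqrt{-7}$ would embed $2.A_7$ in one of the groups $O_4^{\pm}(\F_7)$. This is impossible, as their orders are not divisible by $45$.

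Since $A_7$ is a maximal finite subgroup of $PGL_4(\C)$ \cite{Bli}, we have $\mathsf A=2.A_7$. Let $\chi$ be the quadratic character of $E_0$. By the mass formula \cite{GHY}, the genus of $L_0$ has mass
\[
2^{-3}\,|\zeta(-1)\zeta(-3)L(0,\chi)L(-2,\chi)|=\tfrac18\cdot\tfrac1{12}\cdot\tfrac1{120}\cdot1\cdot\tfrac{16}7=\tfrac1{5040}=\tfrac1{|\mathsf A|}.
\]
So the genus has one class, which gives $GL_4(\Q_2)=\Lambda\, GL_4(\Z_2)$. Finally, the image $A_7$ of $\mathsf A$ in $GL_4(\F_2)$ has index $8$, while the stabilizer of a flag has the coprime index $105$. Hence $GL_4(\Z_2)=\mathsf AP_0$.
\end{proof}

\subsection{The gates}

Give $\mO_E^{n-4}$ the standard Hermitian form, and put
\[
L=\mathfrak Q\,(L_0\otimes_{\mO_0}\mO_E)\ \oplus\ \mO_E^{n-4}.
\]
This lattice is totally positive definite and self-dual. Let $\bG$ be the unitary group of $L\otimes E$ over $F$, and $\bK$ the stabilizer of $L$ in its finite adelic points. Every local factor of $\bK$ is hyperspecial.

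Let $\Gamma$ be the isometry group of $L[1/2]$, modulo scalars. The place $v$ embeds $\Gamma$ in $U$. The place $2$ embeds it as a cocompact lattice in $G=PGL_n(F_2)$; note that the scalar isometry $\varpi/\bar\varpi$ has valuation one. Here we use a basis of $L\otimes_{\mO_E}\mO$ consisting of $b_1,b_2,b_3$, then the basis of $\mO^{n-4}$, and then $b_4$.

Let $K=PGL_n(\mO)$. Let $P\le K$ be the stabilizer modulo $2$ of the flag spanned by the first basis vector and by the first $n-1$ basis vectors. Acting trivially on the second summand of $L$, the group $\Lambda$ maps to $\Gamma$, and $P_0$ maps to $P$. For $z=(i,j)\in\Z^2$ put
\[
t_z=\diag(2^{-i},1,\dots,1,2^{j}),\qquad |z|=|i|+|j|.
\]
The double cosets $Kt_zK$ with $z\in\N^2$ are distinct, and we say that their elements have \emph{type} $z$. The gate set is
\begin{equation}\label{eq:gates}
S=S_{n,R}=\Gamma\cap\bigcup_{z\in\N^2,\ |z|=R}Pt_zP .
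\end{equation}
The next lemma is standard. Such double cosets are the geodesic flows used in \cite{LLP}.

\begin{lem}\label{lem:cosets}
For $z,z'\in\N^2$ we have $Pt_zP\cdot Pt_{z'}P=Pt_{z+z'}P$ and $|Pt_zP/P|=q^{(n-1)|z|}$. For $\gamma\in G$, the set $\{p\in P: pt_z\in\gamma P\}$ has measure $q^{-(n-1)|z|}\vol(P)$ if $\gamma\in Pt_zP$, and is empty otherwise.
\end{lem}

\begin{proof}
Write $P=N^-MN^+$, with factors that are lower unipotent, diagonal and upper unipotent for the block sizes $(1,n-2,1)$. The element $t_z$ centralizes $M$, and satisfies $t_zN^-t_z^{-1}\le N^-$ and $t_z^{-1}N^+t_z\le N^+$. This gives the product formula. It also gives
\[
|Pt_zP/P|=[P:P\cap t_zPt_z^{-1}]=[N^-:t_zN^-t_z^{-1}]=q^{(n-2)i+(n-2)j+(i+j)}.
\]
The last set in the lemma, when nonempty, is a coset of $P\cap t_zPt_z^{-1}$.
\end{proof}

\subsection{Mixing}

Give $X=\Gamma\backslash G$ and $Y=\Gamma\backslash(U\times G)$ their invariant probability measures. We regard functions on $X$ as functions on $Y$. Let $T\le P$ be the diagonal subgroup of $K$.

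\begin{prop}\label{prop:mixing}
There is $c>0$ with the following property. If $\varphi,\psi\in L^2(Y)$ are invariant under $T$ and under the principal congruence subgroup of $K$ of level $2^b$, then for all $z\in\Z^2$,
\[
\Big|\langle t_z\varphi,\psi\rangle-\int\varphi\int\bar\psi\,\Big|\ll q^{n^2b-c|z|}\,\|\varphi\|\,\|\psi\|.
\]
\end{prop}

\begin{proof}
By strong approximation, the isometries of $L[1/2]$ of determinant one are dense in $U$. Hence an $SL_n(F_2)$-invariant function on $Y$ depends only on the determinant of the $G$-coordinate. By \eqref{eq:trans}, some element of $\Lambda$ has determinant of valuation one. So if the function is also $T$-invariant, it is constant. It follows that $\varphi-\int\varphi$ and $\psi-\int\psi$ are orthogonal to all $SL_n(F_2)$-invariant vectors.

We now use the quantitative form of property (T) \cite[Theorem 1.1]{Oh}. In a unitary representation of $G$ without nonzero $SL_n(F_2)$-invariant vectors, $K$-finite unit vectors $\xi,\xi'$ satisfy
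\[
|\langle t_z\xi,\xi'\rangle|\ll(\dim\langle K\xi\rangle\dim\langle K\xi'\rangle)^{1/2}q^{-c|z|}.
\]
In our case both dimensions are at most $q^{n^2b}$.
\end{proof}

\begin{cor}\label{cor:gap}
If $R$ is large, the operator $T_S=|S|^{-1}\sum_{\gamma\in S}\gamma$ has norm at most $\frac12$ on the space $L^2_0(U)$ of functions of mean zero.
\end{cor}

\begin{proof}
For $f\in L^2(U)$ put $\Phi_f(x,g)=\sum_{\gamma\in\Gamma}f(\gamma^{-1}x)\mathbf 1_P(\gamma^{-1}g)$. This is a $P$-invariant function on $Y$, with $\|\Phi_f\|\ll\|f\|$. Unfolding and Lemma \ref{lem:cosets} give, for $z\in\N^2$,
\[
\langle t_z\Phi_f,\Phi_h\rangle=q^{-(n-1)|z|}\vol(P)\sum_{\gamma\in\Gamma\cap Pt_zP}\langle\gamma f,h\rangle .
\]
Apply Proposition \ref{prop:mixing} with $|z|=R$. Taking $f=h=1$ shows that $|\Gamma\cap Pt_zP|\gg q^{(n-1)R}$ for large $R$. Taking $f,h\in L_0^2(U)$ shows that the sum of the elements of $\Gamma\cap Pt_zP$ has norm $O(q^{(n-1)R-cR})$ on $L_0^2(U)$. The constants do not depend on $R$, and summing over $z$ proves the claim.
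\end{proof}

\section{Percolation}\label{sec:perc}

In this section we count the words in $S$. Recall that $Q=q^{(n-1)R}$.

\begin{thm}\label{thm:growth}
If $R$ is large, then $S^{(\ell)}=S^\ell$ and $Q^\ell\le|S^\ell|\ll\ell\, Q^\ell$ for all $\ell\ge1$.
\end{thm}

We change coordinates, so that the first one measures length. For $w=(\tau,s)\in\Z^2$ let $a_w=t_{(s,\tau-s)}$. Distances in the $(\tau,s)$-plane are taken in the supremum norm $\|\cdot\|$. Choose $x\in X$ at random, and say that $w$ is \emph{marked} if $xa_w\in\Gamma P$. The marked points form a random subset of $\Z^2$ of positive density, whose law is translation invariant and does not depend on $R$. The theorem will follow from the next statement.

\begin{prop}\label{prop:chain}
Let $R$ be large and $\ell\ge1$. With probability at least $\frac12$ there are marked points $(Rr,s_r)$, $0\le r\le\ell$, such that $|s_0|\ll R\ell$ and $0\le s_r-s_{r-1}\le R$ for all $r\ge1$.
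\end{prop}

To prove it we sort the unmarked regions into islands of increasing size and isolation, and go around them one scale at a time. This way of organizing random errors is due to G\'acs \cite{Gac}; see also \cite{DRS}.

\subsection{Bad points}

\begin{lem}\label{lem:decouple}
There is an integer $D\ge2$, depending only on $n$, with the following property. Let $\rho\ge1$ and $\|w-w'\|\ge D\rho$. If the events $\mathcal E,\mathcal E'$ are determined by the marks within distance $\rho$ of $w,w'$ respectively, then
\[
\Pr(\mathcal E\cap\mathcal E')\le\Pr(\mathcal E)\Pr(\mathcal E')+2^{-\rho}.
\]
\end{lem}

\begin{proof}
The two indicator functions have the form $\varphi(xa_w)$ and $\psi(xa_{w'})$, where $\varphi,\psi$ are invariant under $\bigcap_{\|y\|\le\rho}a_yPa_y^{-1}$. This group contains $T$ and a principal congruence subgroup of level $2^{O(\rho)}$. By Proposition \ref{prop:mixing}, their covariance is $O(q^{O(\rho)-cD\rho})$.
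\end{proof}

Let $\beta(W)$ be the probability that no point $(0,s)$ with $|s|\le W$ is marked. Proposition \ref{prop:mixing} and Chebyshev's inequality give $\beta(W)\ll1/W$. Lemma \ref{lem:decouple} gives
\[
\beta((D+1)W)\le\beta(W)^2+2^{-W}
\]
for integers $W\ge1$. As $\beta$ is non-increasing, a bound $\beta(W)\ll W^{-k}$ implies $\beta(W)\ll W^{-2k}$. Thus $\beta$ decays faster than any power.

Put $\rho_{m+1}=\rho_m^{3/2}$, where the integer $\rho_0$ is so large that
\begin{equation}\label{eq:scales}
\beta(\rho_0)\le\rho_0^{-8},\qquad 2^{-\rho_m}\le\rho_m^{-16}\ \text{ for all }m,\qquad\sum_{m\ge0}54D\,\frac{\rho_m}{\rho_{m+1}}\le\frac14 .
\end{equation}
Call $w$ \emph{$0$-bad} if no point $w+(0,s)$ with $|s|\le\rho_0$ is marked. Call $w$ \emph{$(m+1)$-bad} if it is $m$-bad, and there is an $m$-bad point $w'$ with
\[
D\rho_m\le\|w-w'\|\le\rho_{m+1}/2 .
\]

\begin{lem}\label{lem:bad}
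A given point is $m$-bad with probability at most $\rho_m^{-8}$.
\end{lem}

\begin{proof}
By induction, whether $w$ is $m$-bad is determined by the marks within distance $\rho_m$ of $w$. The bound holds for $m=0$. If it holds for $m$, then by Lemma \ref{lem:decouple} the probability of being $(m+1)$-bad is at most
\[
(\rho_{m+1}+1)^2\big(\rho_m^{-16}+2^{-\rho_m}\big)\le8\rho_m^{-13}\le\rho_m^{-12}=\rho_{m+1}^{-8}.\qedhere
\]
\end{proof}

\subsection{Geodesics through marked points}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
Let $R\ge8(\rho_0+1)$, and let $M$ be minimal with $\rho_M\ge R\ell$. By Lemma \ref{lem:bad}, with probability at least $\frac12$ there is no $M$-bad point of norm at most $2\rho_M$. Assume this from now on.

We construct functions $f_M,\dots,f_0\colon[0,R\ell]\to\R$ such that the graph of $f_m$ is at distance at least $\rho_m$ from every $m$-bad point. Start with $f_M(\tau)=\tau/2$. Each difference $f_m-f_{m+1}$ will be Lipschitz with constant $54D\rho_m/\rho_{m+1}$. By \eqref{eq:scales}, all the functions then have slopes in $[\frac14,\frac34]$.

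Suppose $f=f_{m+1}$ is given, and write $\rho=\rho_m$, $\rho'=\rho_{m+1}$, so that $\rho'\ge216D\rho$. An \emph{obstacle} is an $m$-bad point at distance less than $\rho$ from the graph of $f$. No obstacle is $(m+1)$-bad. Let $J$ be the set of first coordinates of the obstacles, and put
\[
f_m=f+h,\qquad h(\tau)=9D\rho\,\max\Big(0,\ 1-\frac{6\dist(\tau,J)}{\rho'}\Big),
\]
with $h=0$ if $J$ is empty.

Suppose that some $m$-bad point $w$ is at distance less than $\rho$ from $(\tau,f_m(\tau))$. If $h(\tau)=0$, then $w$ is an obstacle and $\dist(\tau,J)<\rho$, which is absurd. So there is an obstacle $w'=(\tau',s')$ with $|\tau-\tau'|<\rho'/6$. Since $f$ is $1$-Lipschitz,
\begin{equation}\label{eq:near}
|s'-f(\tau)|\le|\tau-\tau'|+2\rho .
\end{equation}
Hence $\|w-w'\|\le\rho'/6+3\rho+9D\rho\le\rho'/2$. As $w'$ is not $(m+1)$-bad, we must have $\|w-w'\|<D\rho$. So both $|\tau-\tau'|$ and $|f_m(\tau)-s'|$ are less than $(D+1)\rho\le\rho'/12$. The first of these bounds gives $h(\tau)>\frac92D\rho$. The two together, with \eqref{eq:near}, give
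\[
h(\tau)\le(D+1)\rho+(D+3)\rho\le4D\rho .
\]
This contradiction shows that $f_m$ has the required property.

In particular, the points $(Rr,\lfloor f_0(Rr)\rfloor)$ are not $0$-bad. So there are marked points $(Rr,s_r)$ with $|s_r-f_0(Rr)|\le\rho_0+1\le R/8$. The slopes of $f_0$ give $0\le s_r-s_{r-1}\le R$. Finally, $0\le f_0(0)\le\sum_{m<M}9D\rho_m\ll R\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By Lemma \ref{lem:cosets},
\begin{equation}\label{eq:words}
S^\ell\subseteq\Gamma\cap\bigcup_{z\in\N^2,\ |z|=R\ell}Pt_zP .
\end{equation}
Thus the type of a word determines its length, and $S^{(\ell)}=S^\ell$. A coset of $P$ contains at most $|\Gamma\cap P|$ elements of $\Gamma$, which gives the upper bound.

For the lower bound, let $w_r=(Rr,s_r)$ be as in Proposition \ref{prop:chain}. Write $xa_{w_0}=\Gamma p$ with $p\in P$. Since $w_r$ is marked, $pa_{w_r-w_0}=\gamma_rp_r$ with $\gamma_r\in\Gamma$ and $p_r\in P$, where we take $\gamma_0=1$. Then
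\[
\gamma_{r-1}^{-1}\gamma_r=p_{r-1}\,a_{w_r-w_{r-1}}\,p_r^{-1}\in S .
\]
So $\gamma=\gamma_\ell$ lies in $S^\ell$, and $pt_z\in\gamma P$, where $z$ is the type of $\gamma$.

For fixed $w_0$ and $\gamma$, Lemma \ref{lem:cosets} confines $x$ to a set of measure $O(Q^{-\ell})$. There are $O(\ell)$ choices of $w_0$, so $\frac12\ll\ell\,|S^\ell|\,Q^{-\ell}$. Applying this to $k\ell$ gives $|S^\ell|^k\ge|S^{k\ell}|\gg Q^{k\ell}/(k\ell)$, and we let $k\to\infty$.
\end{proof}

\section{Automorphic Representation Theory}\label{sec:auto}

In this section we show that the elements of $\Gamma$ of a given type do not cluster in $U$. Fix a smooth function $\phi\ge0$ on $[0,\infty)$, supported in $[0,1)$ and equal to $1$ near $0$. For small $\delta$, let $f_\delta$ be the multiple of $\phi(\dist(\cdot,1)/\delta)$ with integral one over $U$.

\begin{thm}\label{thm:moment}
There is $C=C(n)$ such that, for all $z\in\N^2$ with $|z|$ large and for $\delta=q^{-|z|/(n+1)}$,
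\[
\Big\|\sum_{\gamma\in\Gamma\cap Kt_zK}f_\delta(\gamma^{-1}\,\cdot\,)\Big\|_{L^2(U)}\ll|z|^{C}q^{(n-1)|z|}.
\]
\end{thm}

\subsection{Representations of level one}

Consider the unitary group of a totally positive definite self-dual $\mO_E$-lattice. An automorphic representation of it has \emph{level one} if it has a nonzero vector fixed by the adelic stabilizer of the lattice. We need the following known results.

\begin{thm}\label{thm:known}
Let $\pi$ be an automorphic representation of $\bG$ of level one.
\begin{enumerate}
\item There are positive integers $a_i,m_i$ with $\sum a_im_i=n$, and conjugate self-dual cuspidal representations $\sigma_i$ of $GL_{a_i}(\A_E)$, unramified at all finite places, such that $\pi$ has base change
\[
\mathop{\boxplus}_i\ \mathop{\boxplus}_{k=1}^{m_i}\ \sigma_i\,|\det|^{\frac{m_i+1}2-k}.
\]
That is, the infinitesimal characters correspond, and so do the Satake parameters at all finite places.
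\item The representation $\pi$ has multiplicity one in $L^2(\bG(F)\backslash\bG(\A_F))$.
\item Let $\sigma$ be a regular algebraic, conjugate self-dual cuspidal representation of $GL_a(\A_E)$, unramified at all finite places. Then $\sigma$ is tempered at all finite places. It is the base change of a representation of level one of the unitary group of $\mO_E^a$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Corollaire 5.3]{Lab} together with \cite{MW}. Part (3) is \cite{Shi,Clo13} and \cite[Th\'eor\`eme 5.4]{Lab}. Part (2) belongs to the endoscopic classification: see \cite{Mok}, \cite{CZ} for anisotropic unitary groups, and \cite{MR} for the packets at the real places. The inputs which \cite{Mok} left open are supplied in \cite{AGI,HD}. Any bound depending only on $n$ would serve us in (2).

Let $\mA$ be the set of $\pi$ of level one such that $\pi_{v'}$ is trivial and $\pi_v$ is trivial on the center. For $\pi\in\mA$, let $\lambda(\pi)\in\Z^n$ be the highest weight of $\pi_v$, and let $m(\pi)=\max_im_i$.

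Let $\boldsymbol\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$. By (1), the $n$ distinct entries of $\lambda(\pi)+\boldsymbol\rho$ are partitioned into strings of consecutive numbers. For each $i$ there are $a_i$ strings of length $m_i$, and their centers form the infinitesimal character of $\sigma_i$ above $v$. The same holds above $v'$, with $\boldsymbol\rho$ in place of $\lambda(\pi)+\boldsymbol\rho$. In particular, the infinitesimal characters of $\sigma_i$ are regular, with entries in $\frac{n-m_i}2+\Z$.

To apply (3) we may have to shift these entries by half an integer. Let $\mathrm N$ be the norm from $E$ to $\Q(\sqrt{-3})$. This extension ramifies at a prime with residue field $\F_7$, modulo which the norm of a unit is a square. So the norm of a unit is a cube root of unity. Since $E$ has class number one, the formula
\[
\eta(x\mO_E)=(\mathrm Nx/|\mathrm Nx|)^3
\]
defines an unramified, conjugate self-dual Hecke character of $E$. Its infinity type is $(y/\bar y)^{\pm3/2}$ at both places. Hence (3) applies either to $\sigma_i$ or to $\sigma_i\otimes\eta$.

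\subsection{Density}

\begin{prop}\label{prop:density}
For $1\le m\le n$ and $H\ge1$,
\[
\sum_{\substack{\pi\in\mA:\ m(\pi)=m\\ \|\lambda(\pi)\|\le H}}\dim\pi_v\ \ll\ H^{(n+1)(n-m)} .
\]
\end{prop}

\begin{proof}
Base change is injective on spherical representations, so $\pi$ is determined by the pairs $(\sigma_i,m_i)$. We may fix the $a_i$ and $m_i$. Put $r=n-m$. One string has length $m$, so the number $s=\sum a_i$ of strings is at most $r+1$.

Above $v'$, there are $O(1)$ choices for the centers of the strings. Above $v$, the centers are $s$ elements of $\frac12\Z$ of size $O(H)$. They satisfy one linear relation, as the entries of $\lambda(\pi)$ sum to zero. So there are $O(H^{r})$ choices for the infinitesimal characters of all the $\sigma_i$.

Fix one such choice. The automorphic forms of level one and given weight on a definite unitary group form a space of dimension at most the class number times the dimension of the weight representation. By Theorem \ref{thm:known}(3) and Weyl's dimension formula, there are therefore $O(H^{a_i(a_i-1)/2})$ choices of $\sigma_i$. Moreover $\sum_i\binom{a_i}2\le\binom s2\le\binom{r+1}2$.

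Finally, a string of length $m$ forces $m$ entries of $\lambda(\pi)$ to be equal. So $\dim\pi_v\ll H^{\binom n2-\binom m2}=H^{mr+\binom r2}$. The total exponent is
\[
r+\binom{r+1}2+mr+\binom r2=r(1+r+m)=(n-m)(n+1).\qedhere
\]
\end{proof}

\subsection{Hecke operators}

Let $T_z$ be the Hecke operator at $2$ which sums over the cosets in $Kt_zK/K$. Denote by $T_z(\pi)$ its eigenvalue on $\pi^{\bK}$.

\begin{lem}\label{lem:hecke}
For $\pi\in\mA$ and $z\in\N^2$,
\[
|T_z(\pi)|\ll(1+|z|)^{n^2}q^{(n+m(\pi)-2)|z|/2}.
\]
\end{lem}

\begin{proof}
Let $\nu=(j,0,\dots,0,-i)$, and let $\chi_\nu$ be the character of $GL_n(\C)$ of highest weight $\nu$. The Satake transform of $T_z$ has nonnegative coefficients, which are at most those of $q^{\langle\nu,\boldsymbol\rho\rangle}\chi_\nu$ \cite{Gro}. Here $\langle\nu,\boldsymbol\rho\rangle=(n-1)|z|/2$. The character $\chi_\nu$ is a sum of $O((1+|z|)^{n^2})$ monomials, whose exponent vectors have $\ell^1$-norm at most $|z|$. By Theorem \ref{thm:known}(1) and (3), every Satake parameter $\alpha$ of $\pi$ at $2$ satisfies $|\alpha|^{\pm1}\le q^{(m(\pi)-1)/2}$.
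\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Let $Z$ be the quotient of $\bG(F)\backslash\bG(\A_F)$ by $\bK$, by $\bG(F_{v'})$ and by the center of $\bG(F_v)$. It is a finite union of quotients of $U$ by finite groups, and
\[
L^2(Z)=\bigoplus_{\pi\in\mA}\pi^{\bK},\qquad\pi^{\bK}\cong\pi_v\ \text{ as a representation of }U.
\]
The space $Y/K$ is a $T_z$-stable union of components of $Z$. Define $\Phi$ on $Y/K$ by
\[
\Phi(x,g)=\sum_{\gamma\in\Gamma}f_\delta(\gamma^{-1}x)\mathbf 1_K(\gamma^{-1}g),
\]
and extend it by zero to $Z$. The function in the theorem is $x\mapsto(T_z\Phi)(x,1)$, so its norm is $O(\|T_z\Phi\|)$.

The class function $f_\delta$ acts on the representation of highest weight $\lambda$ by a scalar $\hat f_\delta(\lambda)$. The Laplacian $\Delta$ satisfies $\|\Delta^kf_\delta\|_1\ll_k\delta^{-2k}$ for every $k$. Hence $\hat f_\delta(\lambda)\ll(1+\delta\|\lambda\|)^{-n^2}$.

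Let $\varphi$ run over an orthonormal basis of $\pi^{\bK}$. By unfolding, $|\langle\Phi,\varphi\rangle|$ is a fixed multiple of $|\hat f_\delta(\lambda(\pi))\varphi(1)|$. The function $\sum_\varphi|\varphi|^2$ is $U$-invariant and has integral $\dim\pi_v$, so its value at $1$ is $O(\dim\pi_v)$. Now use Lemma \ref{lem:hecke}, and apply Proposition \ref{prop:density} with $H=2^k/\delta$ for $k\ge0$:
\begin{align*}
\|T_z\Phi\|^2&\ll\sum_{\pi\in\mA}|T_z(\pi)|^2\,|\hat f_\delta(\lambda(\pi))|^2\dim\pi_v\\
&\ll|z|^{2n^2}\sum_{m=1}^nq^{(n+m-2)|z|}\,\delta^{-(n+1)(n-m)} .
\end{align*}
Since $\delta^{-(n+1)}=q^{|z|}$, every term of the last sum equals $q^{2(n-1)|z|}$.
\end{proof}

\section{Algorithms}\label{sec:alg}

In this section $n$ and $R\equiv2\pmod4$ are fixed, with $R$ large enough for Corollary \ref{cor:gap} and Theorem \ref{thm:growth}. An element of $\Gamma$ is given by a matrix over $E$, up to a scalar. An element of $U$ is given by rational approximations.

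\subsection{Navigation}

\begin{prop}\label{prop:nav}
Given $\gamma\in\langle S\rangle$, a shortest word for $\gamma$ can be found in polynomial time.
\end{prop}

\begin{proof}
The elementary divisors of $\gamma$ over $\mO$ give its type $z$. By \eqref{eq:words}, every word for $\gamma$ has length $\ell=|z|/R$, which is at most linear in the size of the input.

Call an element $\gamma'\in\langle S\rangle$ of type $z'$ \emph{admissible} if $z-z'\in\N^2$ and $\gamma'^{-1}\gamma$ has type $z-z'$. Every prefix of a word for $\gamma$ is admissible. The operator $T_z$ occurs in $T_{z'}T_{z-z'}$ with coefficient one \cite{Gro}, so $z'$ determines the coset $\gamma'K$ of an admissible element. Thus there are $O(\ell^2)$ admissible elements in all. A breadth-first search from the identity, which multiplies on the right by $S$ and keeps only admissible elements, reaches $\gamma$ in polynomial time.
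\end{proof}

\subsection{Approximation}

\begin{thm}\label{thm:approx}
Given $g\in U$ and $0<\delta<\frac12$, a word in $S$ of length $O(\log1/\delta)$ within distance $\delta$ of $g$ can be found in expected time polynomial in $\log1/\delta$.
\end{thm}

The proof uses two lemmas. The first is an analogue of the four-square algorithm of Rabin and Shallit \cite{RaSh}.

\begin{lem}\label{lem:norms}
Given an integer $k\ge0$, one can find $y,y'\in\mO_0$ with $|y|^2+|y'|^2=k$ in expected polynomial time.
\end{lem}

\begin{proof}
As $2$ and $7$ are norms from $\mO_0$, we may assume that $k$ is prime to $14$. By \cite{AEM}, a congruence $\alpha_1^2-d\alpha_2^2\equiv e\pmod k$ with $\gcd(2de,k)=1$ can be solved in random polynomial time, unconditionally and without factoring $k$. Taking $d=-7$ and $e=-1$, we find $\alpha\in\mO_0$ with $|\alpha|^2\equiv-1\pmod k$.

The pairs with $y\equiv\alpha y'\pmod k$ form a sublattice of index $k^2$ in $\mO_0^2$. On it, $(|y|^2+|y'|^2)/k$ is an integer-valued positive quaternary form of determinant $(7/4)^2$. Hermite's constant in dimension four is $\sqrt2$, so the minimum of this form is at most $\sqrt{7/2}<2$. A shortest vector is therefore a solution. In fixed dimension it can be found in polynomial time.
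\end{proof}

The determinant of $V_0$ is a norm, so $V_0$ has an orthonormal basis $e_1,\dots,e_4$. By weak approximation for its unitary group, we may choose this basis to span $L_0\otimes\Z_2$. Then there is an odd integer $M$ such that $\Lambda$ contains every unitary matrix over $\mO_0[1/2]$ which is congruent to the identity modulo $M$.

For a unit vector $x$, let $r_x=1-2xx^*$ be the reflection in $x$. Put
\[
x_\theta=\cos\theta\;e_1+\sqrt{-1}\,\sin\theta\;e_2,\qquad c(\theta)=r_{x_\theta}r_{e_1}.
\]
This is a plane rotation by the angle $2\theta$, so $c$ is a nontrivial one-parameter subgroup of $U$.

\begin{lem}\label{lem:circle}
There are $u,u'\in\mathsf A$ for which Theorem \ref{thm:approx} holds for all elements $g=u\,c(\theta)\,u'$.
\end{lem}

\begin{proof}
Take an odd integer $\ell\asymp\log1/\delta$, with a large enough constant. Since $R/2$ is odd, we can write $\ell R/2=2\kappa-1$ with $\kappa\in\N$. Choose odd integers $a,b$ with
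\[
a\equiv2^\kappa\pmod{M^2},\qquad b\equiv0\pmod M,\qquad a^2+7b^2\le4^\kappa,
\]
such that $(a,b\sqrt7)$ is within $O(1)$ of $2^\kappa(\cos\theta,\sin\theta)$. The integer $4^\kappa-a^2-7b^2$ is $O(2^\kappa)$ and is divisible by $4M^2$. So Lemma \ref{lem:norms} gives a vector
\[
\xi=(a,\ b\sqrt{-7},\ 2My,\ 2My')\in\mO_0^4,\qquad\xi^*\xi=4^\kappa .
\]
Let $x=2^{-\kappa}\xi$ and $\gamma=r_xr_{e_1}$. Since $x\equiv e_1\pmod M$, we have $\gamma\in\Lambda$. Since $x=x_\theta+O(2^{-\kappa/2})$, the distance from $\gamma$ to $c(\theta)$ is less than $\delta$. By Proposition \ref{prop:nav}, it remains to find $u,u'$, independent of $\theta$ and $\delta$, with $u\gamma u'\in S^\ell$.

We work in $GL_4(\Q_2)$, and put $d=2\kappa-1$. We have $r_x=1-2^{-d}\xi\xi^*$, where both $\xi$ and $\xi^*$ reduce to $(1,1,0,0)$ modulo $2$. Some entry of $r_x$ has valuation $-d$. As $\xi\xi^*$ has rank one, all minors of $r_x$ have valuation at least $-d$. Since $r_x=r_x^{-1}$, its elementary divisors are $2^{-d},1,1,2^d$. Hence
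\[
\gamma=k_1t^\ell k_2,\qquad t=\diag(2^{-R/2},1,1,2^{R/2}),\quad k_1,k_2\in GL_4(\Z_2).
\]

Consider the flags $\mathcal F=(\langle b_1\rangle,\langle b_1,b_2,b_3\rangle)$ and $\mathcal F^-=(\langle b_4\rangle,\langle b_2,b_3,b_4\rangle)$ of $\F_2^4$. The images and kernels of $2^d\gamma$ and $2^d\gamma^{-1}$ modulo $2$ determine the flags $k_1\mathcal F$ and $k_2^{-1}\mathcal F^-$. These reductions depend only on $\xi$ modulo $2$, which is fixed. So by Proposition \ref{prop:A7} there are fixed $u,u'\in\mathsf A$ such that $uk_1$ stabilizes $\mathcal F$ and $k_2u'$ stabilizes $\mathcal F^-$.

Thus $uk_1\in P_0$, and $k_2u'\in n^-P_0$ for an integral matrix $n^-$ which is lower unipotent for the block sizes $(1,2,1)$. As $t^\ell n^-t^{-\ell}\in P_0$, we obtain
\[
u\gamma u'=p\,t^\ell p',\qquad p,p'\in P_0 .
\]
By \eqref{eq:trans}, for $0\le r\le\ell$ we can write $pt^r=h_rp_r$ with $h_r\in\Lambda$ and $p_r\in P_0$. We may take $h_0=1$ and $h_\ell=u\gamma u'$. Each $h_{r-1}^{-1}h_r=p_{r-1}tp_r^{-1}$ lies in $S$, so $u\gamma u'\in S^\ell$.
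\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Corollary \ref{cor:gap}, $\langle S\rangle$ is dense in $U$. For $s_1,\dots,s_k\in\langle S\rangle$, consider the map
\[
\Psi(\theta_1,\dots,\theta_k)=\big(u\,c(\theta_1)\,u's_1\big)\cdots\big(u\,c(\theta_k)\,u's_k\big).
\]
After right translation, its partial derivatives at $0$ are the vectors $\mathrm{Ad}(g_i)c'(0)$, where $g_1=u$ and $g_{i+1}=g_iu's_iu$. By density, $g_2,\dots,g_k$ can be made close to any prescribed elements. The adjoint representation is irreducible, so with $k=n^2-1$ we can make these vectors a basis. The image of $\Psi$ then contains a ball. As $U$ is compact and connected, some power of this ball is $U$. Repeating the sequence $(s_i)$, we may therefore assume that $\Psi$ is onto. These choices are made once and for all.

Given $g$, we find $\theta_1,\dots,\theta_k$ such that $\Psi(\theta_1,\dots,\theta_k)$ is within $\delta/2$ of $g$. This amounts to solving a system of polynomial equations and inequalities in $\cos\theta_i$ and $\sin\theta_i$. Its size and degree are fixed, and its coefficients have $O(\log1/\delta)$ bits, so it takes polynomial time \cite{BPR}. We then apply Lemma \ref{lem:circle} to each $\theta_i$, with precision $\delta/2k$.
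\end{proof}

\section{Golden Gates}\label{sec:golden}

We now combine the previous sections. Covering is deduced from a second moment, as in \cite{PS}. The only difference is that the words fill a polynomial fraction of the double cosets, and we make up for this with the spectral gap.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Claim (1) and growth are Theorem \ref{thm:growth}. Claim (2) is Theorem \ref{thm:approx}, and navigation is Proposition \ref{prop:nav}.

\emph{Covering.} Let $\delta_\ell=q^{-R\ell/(n+1)}$. A ball of radius $\delta_\ell$ has volume $\asymp\delta_\ell^{n^2-1}=Q^{-\ell}$. Let $\Omega_\ell$ be the $\delta_\ell$-neighborhood of $S^\ell$. The function
\[
\psi=\sum_{\gamma\in S^\ell}f_{\delta_\ell}(\gamma^{-1}\,\cdot\,)
\]
is supported in $\Omega_\ell$, and $\int\psi=|S^\ell|\ge Q^\ell$. Since $f_{\delta_\ell}\ge0$, the inclusion \eqref{eq:words} and Theorem \ref{thm:moment} give $\|\psi\|_2\ll\ell^{C+1}Q^\ell$. By Cauchy--Schwarz,
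\[
\mu(\Omega_\ell)\gg\ell^{-2C-2}.
\]

Let $j=\lceil(C+2)\log_2\ell\rceil$, let $\Omega=\Omega_{\ell-j}$, and let $\Omega'$ be the complement of $S^j\Omega$. Then $\langle T_S^{\,j}\mathbf 1_\Omega,\mathbf 1_{\Omega'}\rangle=0$. By Corollary \ref{cor:gap},
\[
\mu(\Omega)\mu(\Omega')\le2^{-j}\sqrt{\mu(\Omega)\mu(\Omega')},
\qquad\text{so}\qquad
\mu(\Omega')\le\frac{4^{-j}}{\mu(\Omega)}\ll\ell^{-2}.
\]
The set $S^j\Omega$ is the $\delta_{\ell-j}$-neighborhood of $S^\ell$. It is a union of balls of volume
\[
O(Q^{j-\ell})\le\ell^{O(1)}/|S^\ell| .
\]
As $\log|S^\ell|\asymp\ell$, this proves the covering property.

\emph{Approximation.} Suppose that some $\gamma\in S^\ell$ is within distance $\delta$ of $g$, and let $c_0>0$ be a small constant. If $\delta\ge c_04^{-R\ell}$, then Theorem \ref{thm:approx} gives a word of length $O(\ell)$, as required.

Otherwise we recover $\gamma$ itself. In a basis of $L$, consider the numbers $2^{R\ell}\gamma_{ab}(\gamma^{-1})_{cd}$, which determine $\gamma$ up to a scalar. By \eqref{eq:words} they are integral at $\varpi$, and by unitarity at $\bar\varpi$, so they lie in $\mO_E$. Each of them is known from $g$ within $O(2^{R\ell}\delta)$ at the place above $v$, and is $O(2^{R\ell})$ at the place above $v'$. Two elements of $\mO_E$ satisfying these conditions differ by an element of norm $O((4^{R\ell}\delta)^2)<1$, so they are equal. Each number can therefore be found in polynomial time by integer programming in four variables \cite{Len}. Proposition \ref{prop:nav} then writes $\gamma$ as a word of length $\ell$.
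\end{proof}

\end{document}
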